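\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\stname}{}
\newtheorem*{inner}{\stname}
\newenvironment{st}[1]{\renewcommand{\stname}{#1}\begin{inner}}{\end{inner}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sA}{\mathsf{A}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}

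\begin{document}
\title{An Asymptotic Formula for Shifted Convolution Sums with Absolute Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\lambda(n)$ be the Hecke eigenvalues of a Hecke--Maass cusp form for ${\rm SL}_2(\Z)$. Holowinsky proved that $\sum_{n\le x}|\lambda(n)\lambda(n+\ell)|\ll x(\log x)^{-1/7}$ for fixed $\ell\ne0$. We replace this bound by an asymptotic formula, which saves a power of $\log x$ and is uniform in the whole range $0<|\ell|\le x$. Neither the Ramanujan--Petersson conjecture nor the Sato--Tate conjecture is assumed.
\end{abstract}

\section{Introduction}
Let $u$ be a Hecke--Maass cusp form for ${\rm SL}_2(\Z)$ with Hecke eigenvalues $\lambda(n)$. Our subject is the sum
\[
S_\ell(x):=\sum_{1\le n\le x}|\lambda(n)\lambda(n+\ell)|,\qquad \ell\neq0,
\]
where $|\lambda(-n)|=|\lambda(n)|$ and $\lambda(0)=0$. Using an upper-bound sieve, Holowinsky [Ho, Theorem 1] showed that $S_\ell(x)\ll_{u,\ell}x(\log x)^{-\delta}$ with $\delta=1/7$. The saving arises because $|\lambda(n)|$ is small on average and the factorizations of $n$ and $n+\ell$ have little to do with each other. We prove that the two factors are asymptotically independent, apart from local corrections.

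Let $f_p(n):=|\lambda(p^{v_p(n)})|$ for $n\in\Z_p$, give $\Z_p$ its Haar probability measure, and put
\[
\cM(x):=\frac1x\sum_{n\le x}|\lambda(n)|,\qquad \fm_p:=\int_{\Z_p}f_p(n)\,dn,\qquad
\fS(\ell):=\prod_p\frac1{\fm_p^2}\int_{\Z_p}f_p(n)f_p(n+\ell)\,dn .
\]

\begin{st}{Theorem 1}
There is an absolute constant $c>0$ such that, for $x\ge x_0(u)$ and uniformly for $0<|\ell|\le x$,
\begin{equation}\label{main}
S_\ell(x)=\fS(\ell)\,x\,\cM(x)^2\left(1+O_u\big((\log x)^{-c}\big)\right).
\end{equation}
The factors in the main term satisfy
\begin{equation}\label{sizes}
\cM(x)\asymp_u\exp\Big(\sum_{p\le x}\frac{|\lambda(p)|-1}{p}\Big),\qquad
\fS(\ell)\asymp_u\prod_{p\mid\ell}\Big(1+\frac{(1-|\lambda(p)|)^2}{p}\Big).
\end{equation}
\end{st}

\begin{st}{Corollary}
In the same range,
\[
\frac{\fS(\ell)\,x}{(\log x)^{1-1/\sqrt3}}\ll_u S_\ell(x)\ll_u\frac{\fS(\ell)\,x}{(\log x)^{2-4/\sqrt5}} .
\]
The two exponents are $0.4226\ldots$ and $0.2111\ldots$.
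\end{st}

\begin{st}{Remark 1}\normalfont
Remark 1 of [Ho] observes that $\delta$ can be raised to about $1/5$, and names $2(1-8/(3\pi))$ as the limit of the method. By Theorem 1, the relation $S_\ell(x)=x(\log x)^{-2(1-8/(3\pi))+o(1)}$ holds for a fixed $\ell$ if and only if $\sum_{p\le x}|\lambda(p)|/p\sim\frac8{3\pi}\log\log x$. This consequence of the Sato--Tate conjecture is not proved here. The gap in the Corollary comes entirely from this sum over primes, which involves no shift.
\end{st}

\begin{st}{Remark 2}\normalfont
The choice $x=N$, $\ell=-N$ is allowed, and gives an asymptotic formula for $\sum_{n<N}|\lambda(n)\lambda(N-n)|$.
\end{st}

\begin{st}{Remark 3}\normalfont
For $|\ell|\le\exp((\log x)^{2/3})$, and in particular for fixed $\ell$, we quote only long-established results. For larger shifts we also use, once, the main theorem of the recent preprint [O3]: no Dirichlet $L$-function vanishes in $\Re s>7/8$. It enters in Lemma 4.3, where any fixed zero-free half-plane would do.
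\end{st}

\begin{st}{Remark 4}\normalfont
The form $u$ is fixed, and we treat two factors only. The upper bound uniform in $u$ that was sought in [Ho], for use in Quantum Unique Ergodicity, is a separate question; see [Hua].
\end{st}

\subsection{Earlier work and the sources of the method}
Sieve upper bounds for $S_\ell(x)$ are given in [Ho] and [Hua, Proposition 4.1]. The closest asymptotic result that we know is due to Walsh [Wa], who evaluated $\sum d_k(n)d_l(n+h)$ for fixed $h$. He suggested that his method should extend to squares of holomorphic Hecke eigenvalues and to shifts up to $x^{1-\eps}$. Hughes [Hug] treats divisor-bounded functions at shifted primes. In our problem no divisor bound is available, and the Dirichlet series of $|\lambda|$ is not known to continue to the left of $\Re s=1$.

The use of divisibility graphs for correlations is due to Tao [Ta], Helfgott and Radziwi\l\l\ [H-R] and Pilatte [Pi], and it led to the two-point Chowla theorem [O1]. We take the framework of our appendices from OpenAI [O2], as does [Wa]. In that framework one lifts the sum to integers carrying long lists of prime divisors, transfers a norm bound from a model with independent primes, and subtracts comparison operators containing two free products. We need a version in which the shift may be as large as $x$ and one sequence is controlled only in $\ell^2$. We prove it in full, by resampling one residue at a time. A short proof of a related moment bound is in [Hug].

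The small-prime model of \S2.1 is also used in [Wa]. The use of Ramar\'e's identity, and of large values of a short Dirichlet polynomial, follows Matom\"aki and Radziwi\l\l\ [M-R].

The graph method loses large powers of $\log x$ on the major arcs, while in twisted sums of $|\lambda|$ we can save only a small power. We get around this by first projecting away a family of $x^{o(1)}$ twists. The graph method handles what is left, and the projection is estimated with almost no loss.

\subsection{Notation}
Write $f=|\lambda|$, $L=\log x$ and $e(\theta)=e^{2\pi i\theta}$. Multiplicative functions are extended to even functions on $\Z$ vanishing at $0$. For multiplicative $g\ge0$ put
\[
[g]:=\exp\Big(\sum_{p\le x}\frac{g(p)-1}p\Big).
\]
Let $f^*(n):=\max_{d\mid n}f(d)$, which is multiplicative.

Fix a small absolute constant $\eps>0$, and then $\eps_1>0$ small in terms of $\eps$. Implied constants may depend on $u,\eps,\eps_1$, but never on $\ell$. The constants multiplying $\eps$ or $\eps_1$ in an $O$-term are absolute. Set
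\begin{gather*}
w=e^{(\log L)^2},\qquad y_0=\exp(L^\eps),\qquad y=\exp(L^{2\eps}),\qquad z=\exp(L^{1-\eps_1}),\\
J=\exp(L^{1-\eps/2}),\qquad R=\lfloor(\log L)^3\rfloor .
\end{gather*}
The sets $\cW,\cY,\cZ$ consist of the primes up to $w,y,z$ respectively, together with all primes dividing $\ell$. For a set $\mathcal A$ of primes, $n_{\mathcal A}$ is the largest positive divisor of $n$ composed of primes from $\mathcal A$. Let
\[
\cP:=\{y_0<p\le y:\ p\nmid\ell,\ \tfrac12\le f(p)\le3\},\qquad V:=\sum_{p\in\cP}\frac1p,\qquad K:=\lfloor V/10\rfloor,
\]
and let $\omega(n)$ count the primes of $\cP$ dividing $n$. By Lemma 4.1, $\eps\log L\ll V\le\eps\log L+O(1)$. For a tuple $\ba$ of primes, $a$ denotes its product, and $f(\ba)=\prod f(a_i)$; the same convention applies to other functions on $\cP$.

A quantity is \emph{negligible} if it is $O_A(L^{-A})$ for every $A$. Rankin's trick shows that, for $w\le Y\le x$ and $\theta>0$,
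\begin{equation}\label{rankin}
\#\{n\le X:\text{ the $Y$-smooth part of $n$ exceeds }Y^\theta\}\ll XLe^{-\theta}.
\end{equation}
At most $L$ primes $p>w$ divide $\ell$. Their multiples have negligible density, and by \eqref{KS} below their contribution to $\sum f^*(p)^4/p$ is negligible.

\section{Proof of Theorem 1, the projection method}
\subsection{A model for the eigenvalues}
Put $f_0(n):=f(n_\cY)$. Lemma 3c will provide a number $\gamma\ge0$ with
\begin{equation}\label{gamma}
\gamma[f_0]\ll[f],\qquad \cM(x)=\gamma\prod_{p\le y}\fm_p+O\big([f]L^{-1/2000}\big).
\end{equation}
Lemma 4.1 gives $[f],[f_0]\gg L^{-1/4}$ and $\gamma\ll1$. The main step is to replace one factor $f$ by $\gamma f_0$.

\begin{st}{Theorem 2.1}
Let $g\in\{f,f_0\}$, let $h=\pm\ell$, and let $I\subset[1,2x]$ be an interval. For an absolute $c>0$,
\begin{equation}\label{replace}
\sum_{n\in I}\big(f(n)-\gamma f_0(n)\big)g(n+h)\ll x[f][g]L^{-c}.
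\end{equation}
\end{st}

\subsection{Factorization and smoothing}
Lemma 4.2 gives $\sum_{n\le 3x}f^*(n)^4\ll xL^2$. Hence, by H\"older's inequality, in a sum over $n\le 2x$ with terms $O(Lf^*(n)f^*(n+h))$ we may discard $O(xL^{-10})$ values of $n$ at a cost of $O(xL^{-3})$.

We first remove the $n$ with $\omega(n)<K$ or $\omega(n+h)<K$. We have $1_{\omega<K}\le2^{K-\omega}$, and $[2^{-\omega}g]\le e^{-V/4}[g]$ for both choices of $g$. By Lemma 5.3, these $n$ contribute to \eqref{replace} at most
\begin{equation}\label{few}
O\big(xL^{O(\eps_1)}e^{-V/6}[f][g]\big).
\end{equation}
This is acceptable because $\eps_1$ is small in terms of $\eps$.

For a function $\alpha$ on the non-zero integers put
\[
\alpha^\flat(m):=\alpha(m)\binom{K+\omega(m)}K^{-1},\qquad
\mathcal R\alpha(n):=\frac1{K!}\sum_{\ba\in\cP^K,\ a\mid n}f(\ba)\alpha(n/a).
\]
If $p^2\nmid n$ for all $p\in\cP$, then $\mathcal R(g^\flat)(n)=g(n)1_{\omega(n)\ge K}$ for $g\in\{f,f_0\}$. For every $n$ we have $\mathcal R(g^\flat)(n)\le(3e)^Kf^*(n)$, because there are at most $\omega(n)^K$ tuples and each binomial coefficient is at least $(\omega(n)/K)^K$.

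Let $\beta(m)=g^\flat(m)$ if $x^{1/2}<|m|\le3x$, $\omega(m)\le R$ and $g(m)\le L^3$, and let $\beta(m)=0$ otherwise. Put $G=\mathcal R\beta$. Then $0\le G\le L^4$, and $G(n)=g(n)1_{\omega(n)\ge K}$ for all but $O(xL^{-10})$ integers $|n|\le3x$.

Choose a smooth function $0\le W\le1_I$ which equals $1$ at all but $O(xL^{-10})$ integers of $I$. We take it to vanish unless $n,|n+h|\ge xL^{-10}$, and to satisfy $W^{(j)}\ll_j(L^{10}/x)^j$. For $\alpha$ supported on positive $m$ with $m_\cW=1$, define
\begin{equation}\label{Lambda}
\Lambda(\alpha):=\sum_{s=s_\cW\le y}f(s)\sum_{\ba\in\cP^K}\frac{f(\ba)}{K!}\sum_m\alpha(m)W(sam)G(sam+h).
\end{equation}
The integer translates of the tent function $\Delta=1_{[0,1]}*1_{[0,1]}$ sum to $1$. Put
\[
\alpha_v(m):=(f-\gamma f_0)^\flat(m)\,1_{m_\cW=1}\,\Delta(\log m-v).
\]
By \eqref{rankin} we may discard the $n$ with $n_\cW>y$. So, up to \eqref{few} and $O(xL^{-3})$, the sum in \eqref{replace} equals
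\begin{equation}\label{pieces}
\sum_{v\in\Z,\ |v-L|\le L^{3\eps}}\Lambda(\alpha_v).
\end{equation}

\subsection{Projecting onto a sparse family}
Let $\cH_v$ be the space of functions supported on $\{m: v<\log m\le v+2,\ m_\cW=1\}$. We write
\[
\|\alpha\|^2:=\sum_m\frac{|\alpha(m)|^2}{|m|},\qquad\widehat\alpha(\chi,t):=\sum_m\alpha(m)\chi(m)m^{it-1}.
\]
A \emph{sparse family} $\Xi$ is a set of at most $J^2$ pairs $(\chi,t)$, in which $\chi$ is a primitive character whose conductor divides $\ell q$ for some $q\le w$, and $t\in\pi\Z$ satisfies $|\ell t|\le x^{1.01}$. Given $\Xi$, let $\alpha^\sharp$ be the orthogonal projection of $\alpha\in\cH_v$ onto the span of the functions $\overline\chi(m)m^{-it}$ with $(\chi,t)\in\Xi$. The appendices prove the following.

\begin{st}{Theorem 2.3}
For each $v$ in \eqref{pieces} there is a sparse family $\Xi$ such that $\Lambda(\alpha)\ll xL^{-10}\|\alpha\|$ for every $\alpha\in\cH_v$ with $\widehat\alpha=0$ on $\Xi$.
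\end{st}

This applies to $\alpha_v-\alpha_v^\sharp$, whose norm is at most $\|\alpha_v\|\ll1$. For the projection, Lemmas 3d and 5.4 give
\[
\|\alpha_v^\sharp\|\ll[f]L^{-1/4000+O(\eps)},\qquad
\Lambda(\alpha_v^\sharp)\ll xL^{O(\eps)}[g]\,\|\alpha_v^\sharp\| .
\]
Thus \eqref{pieces} is $\ll x[f][g]L^{-1/4000+O(\eps)}$. This proves Theorem 2.1 when $\eps$ is small.

\subsection{Concluding Theorem 1}
Apply Theorem 2.1 with $g=f$. Then split the range of $n$ according to the sign of $n+\ell$, take $|n+\ell|$ as the variable, and apply it with $g=f_0$. By \eqref{gamma},
\[
S_\ell(x)=\gamma^2\sum_{n\le x}f_0(n)f_0(n+\ell)+O(x[f]^2L^{-c}).
\]
Let $\fS_p$ be the factor at $p$ of $\fS(\ell)$. By Lemma 5.1, the mean of $f_0(n)f_0(n+\ell)$ is $\prod_{p\le y}\fm_p^2\fS_p$ up to a negligible error.

If $p\nmid\ell$, then $(f_p(n)-1)(f_p(n+\ell)-1)=0$. With \eqref{KS} this gives
\[
\fS_p=1-(1-1/\fm_p)^2=1+O(p^{-3/2}).
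\]
If $p\mid\ell$, then \eqref{KS} gives $\fS_p=1+(1-f(p))^2/p+O(p^{-3/2})$.

For each fixed $p$, the factor $\fS_p$ is bounded above and below by positive constants independent of $\ell$. For the lower bound, consider the $n$ with $p\nmid n(n+\ell)$. These exist unless $p=2$ and $\ell$ is odd. In that case $\fm_2^2\fS_2=\sum_{j\ge1}f(2^j)2^{-j}$, which is positive because $\lambda(4)=\lambda(2)^2-1$.

This proves the second part of \eqref{sizes}, and shows that $\prod_{p>y}\fS_p-1$ is negligible. The first part of \eqref{sizes} is in Lemma 4.2. Since $\fS(\ell)\gg1$, the formula \eqref{main} follows from \eqref{gamma}. The Corollary follows from Lemma 4.1. \qed

\section{Twisted mean values}
We begin with the near-orthogonality of a sparse family. Put $\varpi=\prod_{p\in\cW}(1-1/p)\asymp(\log L)^{-2}$.

\begin{st}{Lemma 3a}
Let $\Xi$ be a sparse family, $0.9L\le v\le2L$ and $\alpha\in\cH_v$. Then
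\[
\sum_\Xi|\widehat\alpha(\chi,t)|^2\asymp\varpi\|\alpha^\sharp\|^2\le\|\alpha\|^2 .
\]
If $\alpha$ is supported on the $m$ with $m_\cZ=1$, the sum is $\ll\|\alpha\|^2/\log z$.
\end{st}
\begin{proof}
Let $\chi$ be primitive of conductor $k$, and let $t\in\pi\Z$ satisfy $k(1+|t|)\le x^{1.1}$. Use Perron's formula at height about $x^{1/100}$, and the convexity bound $L(\frac12+it,\chi)\ll(k(1+|t|))^{1/4+o(1)}$. For $x^{0.7}\le Y\le x^2$ they give
\[
\sum_{Y<m\le e^2Y}\chi(m)m^{it-1}=2\cdot1_{k=1,\,t=0}+O(x^{-1/200}).
\]
Here we used that $\int_Y^{e^2Y}\eta^{it-1}d\eta=0$ for non-zero $t\in\pi\Z$.

For $Y\ge x^{0.8}$, impose $m_\cW=1$ by M\"obius inversion. The divisors $d>x^{1/10}$ contribute
\[
\ll x^{-1/(10\log w)}\prod_{p\in\cW}\big(1+p^{-1+1/\log w}\big).
\]
So the restricted sum is $2\varpi1_{k=1,\,t=0}+O(\exp(-L/(\log L)^3))$. As $|\Xi|\le J^2$, the Gram matrix of the family in $\cH_v$ differs negligibly, in operator norm, from $2\varpi$ times the identity. This proves the first claim.

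For the second, let $\nu(m)=\sum_{d\mid m}\xi_d$ be an upper-bound sieve of level $x^{1/10}$ for the primes in $\cZ\setminus\cW$, with $|\xi_d|\le1$ and $\varpi\sum\xi_d/d\ll1/\log z$. For the weight $\nu(m)/m$, the same calculation shows that the Gram matrix differs negligibly from $2\varpi\sum\xi_d/d$ times the identity. Since $\nu\ge0$, and $\nu=1$ on the support of $\alpha$, the claim follows.
\end{proof}

For the rest of this section $g\in\{1,f\}$, and $d$ runs over the positive integers composed of primes from $\cZ\setminus\cY$. Put $E_g(\chi,t)=\sum_dg(d)\chi(d)d^{it-1}$. Call $(\chi,t)$ \emph{oscillating} if $\chi$ is primitive of conductor at most $|\ell|w$, $|t|\le x^2$, and either $\chi\ne1$ or $|t|\ge L^{-1/2}$.

\begin{st}{Lemma 3b}
The integral of $|E_g(\chi,t)|^2$ over any interval of length $1$ is $\ll L^{1+O(\eps)}[g]^2$. Restricted to the $t$ for which $(\chi,t)$ is oscillating, it is $\ll L^{1-1/200+O(\eps)}[g]^2$.
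\end{st}
\begin{proof}
Put $P(\chi,t)=\sum_{p\in\cZ\setminus\cY}g(p)\chi(p)p^{it-1}$. By \eqref{KS}, and with $D$ as in Lemma 4.3,
\[
|E_g(\chi,t)|\asymp|e^{P(\chi,t)}|\ll L[g]e^{-D(\chi,t)}.
\]
The majorant principle [Mo, Chapter 7] says that $\int_{-1}^1|\sum a_nn^{it}|^2dt\le3\int_{-1}^1|\sum A_nn^{it}|^2dt$ whenever $|a_n|\le A_n$. Apply it to the Dirichlet series $\exp(\frac34P(\chi,t_0+t))$. By Lemma 4.3(i), and since $3/(2\sqrt2)>1$,
\[
\int_{t_0-1}^{t_0+1}|E_g(\chi,t)|^{3/2}dt\ll(L[g])^{3/2}\int_{-1}^1e^{-\frac32D(1,t)}dt\ll(L[g])^{3/2}L^{-1+O(\eps)}.
\]
The remaining factor $|E_g|^{1/2}$ is bounded pointwise, using $D\ge0$ or Lemma 4.3(ii).
\end{proof}

\begin{st}{Lemma 3c}
There is $\gamma\ge0$ which satisfies \eqref{gamma} and
\begin{equation}\label{lip}
\sum_{m\le X,\ m_\cY=1}(f(m)-\gamma)\ll X[f]L^{-1/1000}\qquad(|\log X-L|\le3L^{3\eps}).
\end{equation}
\end{st}
\begin{proof}
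Let $b(\eta)=e^{-\eta}\sum_{d\le e^\eta}f(d)$ and $b_1(\eta)=e^{-\eta}\sum_{m\le e^\eta,\,m_\cZ=1}f(m)$. Their convolution is
\[
a(v)=e^{-v}\sum_{m\le e^v,\ m_\cY=1}f(m)(v-\log m).
\]
Define $\gamma=a(L)\prod_{p\in\cY}(1-1/p)^{-1}$. Lemma 4.2 gives $\gamma[f_0]\ll[f]$. It also gives $b_1\ll1$ everywhere, and $b_1\ll1/\log z$ on $[L/2,2L]$. Rankin's trick gives $b(\eta)\ll L^{O(1)}e^{-\eta/\log z}$.

For $|\theta|\le4L^{3\eps}$ we have
\[
a(L+\theta)-a(L)=\int\big(b(\eta+\theta)-b(\eta)\big)b_1(L-\eta)\,d\eta,
\]
and the range $|\eta|>L/10$ is negligible. The Fourier transform of $b$ is $E_f(1,t)/(1-it)$. By Cauchy--Schwarz, Plancherel and Lemma 3b, the remaining range contributes
\[
\ll\frac{L^{1/2}}{\log z}\Big(\int|E_f(1,t)|^2\frac{\min(1,\theta^2t^2)}{1+t^2}dt\Big)^{1/2}\ll[f]L^{-1/400+O(\eps)} .
\]
Now $e^va(v)$ is a primitive of the non-decreasing function $\sum_{m\le e^v,\,m_\cY=1}f(m)$. Differencing with step $L^{-1/800}$ shows that, for $|v-L|\le3L^{3\eps}$, this function equals
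\[
e^v\big(a(L)+O([f]L^{-1/800+O(\eps)})\big).
\]
Counting the $m$ with $m_\cY=1$ by Lemma 5.1, we obtain \eqref{lip}.

Finally write $n=sm$ with $s=n_\cY$. Discard $s>\exp(L^{3\eps})$ by \eqref{rankin}, and note that $\sum_sf(s)/s\ll L^{O(\eps)}$. Then \eqref{lip} gives $\sum_{n\le x}(f-\gamma f_0)(n)\ll x[f]L^{-1/2000}$. Lemma 5.1 evaluates the mean of $f_0$, and \eqref{gamma} follows.
\end{proof}

\begin{st}{Lemma 3d}
For every sparse family and $|v-L|\le L^{3\eps}$ we have $\|\alpha_v^\sharp\|\ll[f]L^{-1/4000+O(\eps)}$.
\end{st}
\begin{proof}
By Lemma 3a we have to bound $\sum_\Xi|\widehat\alpha_v|^2$. The part of $\alpha_v$ with $m_\cY>\exp(L^{3\eps})$ has negligible norm. In the remaining part we fix $m_\cY$ and use Minkowski's inequality, which costs $L^{O(\eps)}$. It is then enough to prove, for $|v-L|\le2L^{3\eps}$, that
\begin{equation}\label{Fg}
\sum_\Xi|F_f(\chi,t)-\gamma F_1(\chi,t)|^2\ll[f]^2L^{-1/2000+O(\eps)},
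\end{equation}
where
\[
F_g(\chi,t)=\sum_{m_\cY=1}g(m)\chi(m)m^{it-1}\Delta(\log m-v).
\]
If $\chi=1$ and $|t|\le L^{1/2000}$, partial summation in \eqref{lip} bounds the difference by $O((1+|t|)[f]L^{-1/1000})$. These terms are acceptable.

For the other pairs we treat $F_f$ and $F_1$ separately. We have $F_g(\chi,t)=\int\mu_{\chi,t}(\eta)\Phi_{\chi,t}(v-\eta)\,d\eta$, where
\[
\mu_{\chi,t}(\eta)=\sum_{\eta<\log d\le\eta+1}\frac{g(d)\chi(d)}{d^{1-it}},\qquad
\Phi_{\chi,t}(\eta)=\sum_{\substack{\eta<\log m\le\eta+1\\ m_\cZ=1}}\frac{g(m)\chi(m)}{m^{1-it}}.
\]
The range $\eta>L/20$ gives the transform of a single function in $\cH_v$. That function is bounded by $g$ and supported on integers whose $z$-smooth part exceeds $x^{1/20}$. Its contribution is negligible by \eqref{rankin} and Lemma 3a.

For $-1\le\eta\le L/20$, Lemmas 3a and 4.2 give $\sum_\Xi|\Phi_{\chi,t}(v-\eta)|^2\ll(\log z)^{-2}$. For the pairs under consideration, Plancherel and Lemma 3b give
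\[
\int|\mu_{\chi,t}|^2\ll\int\frac{|E_g(\chi,t+\tau)|^2}{1+\tau^2}d\tau\ll L^{1-1/1000+O(\eps)}[g]^2 .
\]
Indeed, $(\chi,t+\tau)$ is oscillating for $|\tau|\le\frac12L^{1/2000}$, and for $|\tau|\le x$ it is oscillating outside a single unit interval. By Cauchy--Schwarz in $\eta$, these pairs contribute $O([g]^2L^{-1/1000+O(\eps)})$ to $\sum|F_g|^2$. Since $\gamma\ll L^{O(\eps)}[f]$, this proves \eqref{Fg}.
\end{proof}

\section{Estimates for Hecke eigenvalues}
We use the Kim--Sarnak bound [Ki, Appendix 2] for the Satake parameters $\alpha_p^{\pm1}$, labelled so that $|\alpha_p|\ge1$:
\begin{equation}\label{KS}
|\alpha_p|\le p^{7/64},\qquad f(p^j)\le(j+1)p^{7j/64}.
\end{equation}
For $m\le4$ the lift $\operatorname{sym}^mu$ is automorphic, and it is cuspidal because $u$ has level one [G-J], [K-Sh], [Ki]. Hence $L(s,\operatorname{sym}^mu\times\operatorname{sym}^mu)$ has a simple pole at $s=1$ and no other pole or zero in $\Re s\ge1$ [Sh].

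In the logarithm of this function, the higher powers of $p$ contribute $O(|\alpha_p|^8p^{7/8-2\Re s})$. This is summable for $\Re s>15/16$, since $|\alpha_p|^8\ll1+\lambda(p^4)^2$. Therefore $\sum_p(\lambda(p^m)^2-1)p^{-s}$ is holomorphic in $\Re s\ge1$.

As polynomials in $\lambda(p)$, the $\lambda(p^m)^2$ with $0\le m\le4$ span the even polynomials $P$ of degree at most $8$. Let ${\rm ST}(P)$ be the Sato--Tate mean of $P$; for $1,Y^2,Y^4,Y^6,Y^8$ it equals $1,1,2,5,14$. The Wiener--Ikehara theorem, followed by evaluation at $s=1+1/\log X-it$, gives for such $P$ and for $|t|\le1$
\begin{equation}\label{moments}
\sum_{p\le X}P(\lambda(p))\log p=({\rm ST}(P)+o(1))X,\qquad
\sum_{p\le X}\frac{P(\lambda(p))-{\rm ST}(P)}{p^{1-it}}\ll1 .
\end{equation}
We shall also use
\begin{equation}\label{minor}
|Y|\ge\frac{6Y^2-Y^4}{4\sqrt2},
\end{equation}
which is the inequality $s(s-1)^2(s+2)\ge0$ for $s=|Y|/\sqrt2$. The right side has mean $1/\sqrt2$.

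\subsection{Sums over primes}
The polynomial method in the next lemma goes back to [Ra] and [E-M-S]; see [W-X] for Maass forms.

\begin{st}{Lemma 4.1}
Let $2\le X_1\le X_2$ and $\Theta=\log(\log X_2/\log X_1)$. With all sums over $X_1<p\le X_2$,
\begin{gather*}
\frac{3+\sqrt3}6\,\Theta-O(1)\le\sum\frac{f(p)}p\le\frac2{\sqrt5}\,\Theta+O(1),\\
\sum_{f(p)\le1/5}\frac1p\le\frac38\Theta+O(1),\qquad\sum_{1/2\le f(p)\le3}\frac1p\ge\frac14\Theta-O(1).
\end{gather*}
\end{st}
\begin{proof}
Gauss quadrature for ${\rm ST}$ has nodes $2\cos(j\pi/N)$ and weights $\frac2N\sin^2(j\pi/N)$ for $1\le j<N$. It is exact up to degree $2N-3$. Applied to $|Y|$, it gives $2/\sqrt5$ for $N=5$ and $(3+\sqrt3)/6$ for $N=6$.

Let $P_+$ be the cubic tangent to $\sqrt t$ at $t=(3\pm\sqrt5)/2$. Let $P_-$ be the quartic that vanishes at $0$ and is tangent to $\sqrt t$ at $1$ and $3$. The fourth derivative of $\sqrt t$ is negative and the fifth is positive, so Hermite's remainder formula gives $P_-(Y^2)\le|Y|\le P_+(Y^2)$. Equality holds at the respective nodes, and \eqref{moments} gives the first claim.

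The other two claims follow from
\[
1_{|Y|\le1/5}\le\tfrac18(Y^4-4Y^2+3)^2,\qquad1_{1/2\le|Y|\le3}\ge\tfrac1{20}(Y^2-\tfrac14)(9-Y^2).\qedhere
\]
\end{proof}

\subsection{Sums over integers}
\begin{st}{Lemma 4.2}
If $g\ge0$ is multiplicative and $g(p^j)\ll f^*(p^j)^4$, then
\[
\sum_{n\le X}g(n)\ll X\exp\Big(\sum_{p\le X}\frac{g(p)-1}p\Big).
\]
Moreover $\cM(x)\asymp[f]$.
\end{st}
\begin{proof}
By \eqref{moments} and \eqref{KS},
\[
\sum_{p\le X}g(p)\log p\ll X,\qquad\sum_p\sum_{j\ge2}\frac{g(p^j)\log p^j}{p^j}\ll1 .
\]
Under these conditions, [H-T, Theorem 01] bounds the sum by a constant times $\frac X{\log X}\sum_{n\le X}g(n)/n$. This gives the upper bounds.

For the lower bound, keep the $n=mp$ with $m\le x^{1/3}$ and $p>x^{1/2}$. By \eqref{moments} and \eqref{minor}, $\cM(x)\gg L^{-1}\sum_{m\le x^{1/3}}f(m)/m$. Under the weights $f(m)/m$ on squarefree $x^\theta$-smooth integers, $\log m$ has mean $O(\theta L)$. For a small fixed $\theta$, Markov's inequality therefore shows that the last sum is at least $\frac12\prod_{p\le x^\theta}(1+f(p)/p)\gg L[f]$.
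\end{proof}

\subsection{Twisted sums over primes}
\begin{st}{Lemma 4.3}
Let $g\in\{1,f\}$ and $D(\chi,t)=\sum_{p\in\cZ\setminus\cY}g(p)(1-\Re\chi(p)p^{it})/p$.

\textnormal{(i)} If $|t|\le1$, then $D(1,t)\ge2^{-1/2}\log(1+|t|L)-O(\eps\log L)$.

\textnormal{(ii)} If $(\chi,t)$ is oscillating, then $D(\chi,t)\ge\frac1{100}\log L$.
\end{st}
\begin{proof}
Extending the sum to all $p\le x$ changes it by $O(\eps\log L)$. Part (i) then follows from \eqref{minor}, \eqref{moments} and
\[
\sum_{p\le x}\frac{1-\cos(t\log p)}p=\log(1+|t|L)+O(1).
\]
In (ii) we may now assume that $\chi\ne1$ or $|t|\ge1$. With $z_1=\exp(L^{3/4})$ we have
\begin{equation}\label{zerofree}
\Re\sum_{z_1<p\le z}\chi(p)p^{it-1}\le O(1).
\end{equation}
For $|\ell|\le\exp(L^{2/3})$ this follows by the usual contour shift from the Vinogradov--Korobov region [Mo, Chapter 9]. Apart from one possible real zero $\beta_0$, that region excludes zeros with $\Re s\ge1-c'L^{-2/3}(\log L)^{-1/3}$ and height at most $x^3$. The pole contributes $O(1)$. An exceptional zero contributes $-\int_{\log z_1}^{\log z}e^{-(1-\beta_0)\eta}\cos(t\eta)\,d\eta/\eta$, which is bounded above.

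For larger $\ell$ we use instead the half-plane $\Re s>7/8$ of [O3]. It gives $\sum_{p\le X}\chi(p)p^{it}\log p$ with error $O(X^{0.99}L^2)$ for $X\le x$, and \eqref{zerofree} again follows.

Put $\Theta=(\frac14-\eps_1)\log L$. We keep only the primes in $(z_1,z]$ with $g(p)>1/5$. Then \eqref{zerofree} and Lemma 4.1 give $D\ge\frac15(\Theta-2\cdot\frac38\Theta)-O(1)$.
\end{proof}

\section{Sieve lemmata}
This section proves the upper bounds used in \S2.

\subsection{Small prime factors of two linear forms}
The first lemma is the Kubilius model for a pair of forms.

\begin{st}{Lemma 5.1}
Let $l_1,l_2$ be linear polynomials over $\Z$. Let $\mathcal A$ be a set of primes $p\le z$, modulo which neither polynomial vanishes identically. Let $m$ be uniform in an interval of length at least $x^{1/2}$. Then the law of $(l_1(m)_{\mathcal A},l_2(m)_{\mathcal A})$ differs negligibly, in total variation, from its law for Haar-random $m\in\prod_p\Z_p$.
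\end{st}
\begin{proof}
Prescribe the two values $d_1,d_2\le x^{1/20}$. If they are possible at all, this places $m$ in one class modulo ${\rm lcm}(d_1,d_2)$. It then excludes at most two classes of the new variable modulo each $p\in\mathcal A$. The fundamental lemma of the sieve [I-K, Lemma 6.3], with level $x^{1/10}$, gives the Haar probability with a negligible relative error and an absolute error $O(x^{-1/3})$. Now sum over $d_1,d_2$. The remaining values have negligible Haar probability by Rankin's trick, and hence negligible probability under both laws.
\end{proof}
By Cauchy--Schwarz, a function with mean square $L^{O(1)}$ under both laws has the same mean under each, up to a negligible error.

\subsection{Upper bounds for shifted sums}
Put $\cQ=\cZ\setminus\cW$. By a \emph{weight} we mean a multiplicative function $\nu$ with $\nu(n)=\nu(n_\cQ)$ and $0\le\nu\le e^{3\omega}f^*$. As before, $h=\pm\ell$.

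\begin{st}{Lemma 5.2}
Let $\nu$ be a weight. Let $\sigma,\rho\ge0$ be sequences, with $\sigma$ supported on $(w,x^{1/3}]$. Suppose that $\sigma$, $\rho$ and their Dirichlet convolution have mean square $L^{O(1)}$ on $[1,X]$ for all $X\le3x$. Then
\[
\sum_{n\le3x}(\sigma*\rho)(n)\nu(n+h)\ll[\nu]\sum_{n\le3x}(\sigma*\rho)(n)+xL^{-10}.
\]
\end{st}
\begin{proof}
The fourth moment of $\nu$ is $L^{O(1)}$, so we may replace $\nu$ by $\min(\nu,L^C)$ for a large constant $C$. The Haar mean of this function is $O([\nu])$. Subtract that mean and call the result $\nu_0$.

Restrict $\sigma$ to a dyadic range $S<s\le2S$, and apply Cauchy--Schwarz in the variable of $\rho$. The diagonal terms save a factor $S\ge w/2$. So it suffices to show that, for $s\ne s'$, the mean of $\nu_0(sm+h)\nu_0(s'm+h)$ over $m\le3x/\max(s,s')$ is negligible.

We pass to Haar measure by Lemma 5.1. At a prime $p\in\cQ$, the two valuations are within $O(p^{-2})$, in total variation, of the valuations of two independent Haar variables. The exceptions are the $p\mid ss'(s-s')$, where the distance is $O(1/p)$. The total distance is $O(L/w)$, and for independent variables the mean is zero.
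\end{proof}

For $g\in\mathcal F:=\{f,\,f_0,\,2^{-\omega}f,\,2^{-\omega}f_0\}$, write $\nu_g(n)=g(n_\cQ)$ and $\tilde g(n)=g(n/n_\cQ)$.

\begin{st}{Lemma 5.3}
For $g,g_1,g_2\in\mathcal F$ and any weight $\nu$,
\begin{align}
\sum_{|n|\le3x}\nu_g(n)\tilde g(n)^2\nu(n+h)&\ll xL^{O(\eps_1)}\big([g][\nu]+L^{-1}[\nu^2]^{1/2}\big),\label{U1}\\
\sum_{n\le2x}g_1(n)g_2(n+h)&\ll xL^{O(\eps_1)}[g_1][g_2].\label{U2}
\end{align}
\end{st}
\begin{proof}
The primes outside $\cQ$ contribute $O(\eps_1\log L)$ to $\sum_{p\le x}f^*(p)^4/p$. Hence $[\nu_g]$ and $[\nu_g\tilde g^2]$ are both $L^{O(\eps_1)}[g]$.

In \eqref{U1} we may take $n>0$, after changing the sign of $h$ if necessary. Put $s=n_\cQ$. The terms with $s>x^{1/3}$ are removed by \eqref{rankin} and H\"older's inequality. The terms with $1<s\le x^{1/3}$ are covered by Lemmas 5.2 and 4.2. For $s=1$ we use Cauchy--Schwarz with
\[
\sum_{n\le3x,\ n_\cQ=1}g(n)^4\ll xL^{-1+O(\eps_1)},\qquad
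\sum_{n\le3x,\ n_\cQ=1}\nu(n+h)^2\ll xL^{-1+O(\eps_1)}[\nu^2].
\]
These bounds come from Lemmas 4.2 and 5.1.

By Cauchy--Schwarz, the square of the sum in \eqref{U2} is at most
\[
\sum_{n\le2x}(\nu_{g_1}\tilde g_1^2)(n)\,\nu_{g_2}(n+h)\cdot\sum_{n\le2x}\nu_{g_1}(n)\,(\nu_{g_2}\tilde g_2^2)(n+h).
\]
Apply \eqref{U1} to each factor. Its second term is absorbed, since $[\nu_{g_i}^2]\ll1$ and $[g_i]\gg L^{-1/4}$.
\end{proof}

\subsection{The norm of $\Lambda$}
\begin{st}{Lemma 5.4}
For $|v-L|\le L^{3\eps}$ and $\alpha\in\cH_v$ we have $\Lambda(\alpha)\ll xL^{O(\eps)}[g]\|\alpha\|$.
\end{st}
\begin{proof}
Write $\Lambda(\alpha)=x\sum\alpha(m)\rho(m)/m$ with $\rho\in\cH_v$. For $j=1,2$ we have
\[
\sum_{s,\ba}\frac{f(s)^jf(\ba)}{K!\,sa}\ll L^{O(\eps)}.
\]
Since $G\le L^4$ and $sam\le2x$, it follows that $0\le\rho\le L^5$.

Now $x\|\rho\|^2=\Lambda(\rho)$. We have $G\le g$ except at the multiples of $p^2$ with $p\in\cP$, and these contribute $O(xL^{-10})$. By Cauchy--Schwarz, the square of the remaining part is at most
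\[
\sum_{sam\le2x}f(s)^2\frac{f(\ba)}{K!}\rho(m)^2\nu_g(sam+h)\cdot\sum_{n\le2x}e^{3\omega(n)}(\nu_g\tilde g^2)(n+h).
\]
Here we used that $n=sam$ determines $s$, and that $\sum_{a\mid n}f(\ba)/K!\le e^{3\omega(n)}$. By Lemma 5.2 the first factor is $\ll xL^{O(\eps)}[g]\|\rho\|^2+xL^{-10}$. By \eqref{U1} the second is $\ll xL^{O(\eps)}[g]$. Hence $\|\rho\|\ll L^{O(\eps)}[g]$.
\end{proof}

\appendix
\section{Reducing to a sparse family of characters}
In the appendices, constants in exponents may depend on $\eps$. The symbol $\cL$ stands for any quantity $\exp(O((\log L)^2))$, so that $\cL e^{-R}$ is negligible.

\subsection{Kernels and their bilinear forms}
Let $M=\lfloor L^{1/10}\rfloor$. Give each $p\in\cP$ the probability $1/(pV)$, and let $\E_\ba$ denote the mean over tuples with independent entries.

A \emph{kernel} of order $k$ is a function $\cK(j,\ba,\bb)$ on $\Z\times\cP^k\times\cP^k$, where $K\le k\ll\log L$. We require that $\cK^*(j)=\max_{\ba,\bb}|\cK(j,\ba,\bb)|$ satisfy
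\begin{equation}\label{adm}
\sum_j\cK^*(j)\le L^{O(1)},\qquad\sum_{|j|>y^M}\cK^*(j)\le y_0^{-1/2},\qquad\sum_{j:\,p\mid j}\cK^*(j)\le y_0^{-1/2}\quad(p\in\cP).
\end{equation}
A kernel defines an arithmetic form and a model form:
\begin{align*}
\mathcal B_\cK(\alpha,\beta)&:=V^{-2k}\sum_{j,\ba,\bb}\cK(j,\ba,\bb)\sum_{bm'-am=jh}\frac{\alpha(m)\beta(m')}{|am\,bm'|^{1/2}},\\
\mathcal I_\cK(F,G)&:=\sum_{n,j\in\Z}\E_{\bd,\ba,\bb}\,\cK(j,\ba,\bb)F(n;\bd,\ba)G(n+jhd;\bd,\bb).
\end{align*}
Here $\alpha$ and $\beta$ are supported on $x^{1/2}<|m|\le x^2$, and $\bd\in\cP^{M-k}$. The functions $F,G\in L^2(\Z\times\cP^M)$ are symmetric in the $M$ primes.

An integer has at most $L^k$ representations as $am$. So for any $\pi\ge0$ on $\cP^k$,
\begin{equation}\label{triv}
\sum_n\frac1{|n|}\Big(\sum_{am=n}\pi(\ba)|\alpha(m)|\Big)^2\le\cL\|\alpha\|^2\,\E_\ba\pi(\ba)^2 .
\end{equation}
In particular $|\mathcal B_\cK(\alpha,\beta)|\le\cL\|\alpha\|\|\beta\|$. The following transference theorem is proved in Appendix B.

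\begin{st}{Theorem A.1}
Suppose that a collection of $L^{O(1)}$ kernels satisfies
\[
\sum_\cK\mathcal I_\cK(F,G)\ll L^{-50}\|F\|\|G\|
\]
for all symmetric $F,G$. If $|\beta|\le1$, and $\beta(m)=0$ whenever $\omega(m)>R$, then $\sum_\cK\mathcal B_\cK(\alpha,\beta)\ll L^{-49}\|\alpha\|$.
\end{st}

\subsection{Comparison kernels}
For real $\tau$ put
\[
c_\tau(p)=\frac{f(p)p^{i\tau}}{(\E f^2)^{1/2}},\qquad\cK_\tau(j,\ba,\bb)=1_{j=1}\,c_\tau(\ba)c_0(\bb)\quad(\ba,\bb\in\cP^K).
\]
Thus $|c_\tau|\le6$ and $\E|c_\tau|^2=1$.

\begin{st}{Lemma A.2}
There is $Q=L^{O(1)}$ such that $\cK_\tau$, together with $L^{O(1)}$ kernels of the form
\begin{equation}\label{comp}
\cK(j,(\br',\ba),\bb)=\kappa(j)\,1_{r'\in\mathcal U}\,c_0(\br')c_\tau(\ba)\,c(\bb),\qquad |c|\le6^k,
\end{equation}
satisfies the hypothesis of Theorem A.1. In each of them $\br'$ is a non-empty tuple and $\mathcal U\subset(U',2U']$. The function $\widehat\kappa(\phi)=\sum\kappa(j)e(j\phi)$ is bounded by $1$, and is supported within $2/H$ of $q^{-1}\Z$. Here $q\le Q$, $H=UU'/Q$ and $U,U'\ge y_0/2$. The lengths of the tuples and the data $q,U,U',\mathcal U$ do not depend on $\tau$.
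\end{st}
\begin{proof}
Take Fourier transforms in $n$. At frequency $\theta$, a kernel acts through the multiplier $\sum_j\cK(j,\ba,\bb)e(j\theta hd)$. So we may fix $\theta$ and work with symmetric unit vectors $F,G\in L^2(\cP^M)$. The form of $\cK_\tau$ is then $\E_\bd\,e(\theta hd)F_0(\bd)G_0(\bd)$, where
\[
F_0(\bd)=\E_\ba c_\tau(\ba)F(\bd,\ba),\qquad G_0(\bd)=\E_\bb c_0(\bb)G(\bd,\bb).
\]

\emph{Freeing two products.} Let $P_i$ be the orthogonal projection onto $\overline{c_\tau}$ in the $i$-th prime, and let $P_i'$ be the projection onto $c_0$. Take $K_1=CK$, with a constant integer $C$ so large that $\binom{K+K_1}K\ge L^{100}$. We have
\[
\Big\|\prod_{i\le K_1}(1-P_i)F_0\Big\|=\Big\|\prod_{i\le K_1}(1-P_i)\prod_{i>M-K}P_i\,F\Big\|.
\]
There are $\binom{K+K_1}K$ ways to place the $K$ factors $P_i$ among these $K+K_1$ positions. They give mutually orthogonal projections, and by symmetry the images of $F$ have equal norms. So the norm above is at most $L^{-50}$. The same holds for $G_0$, with the $P_i'$ for $K_1<i\le2K_1$.

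Expand the two products. Up to $O(L^{-50})$, the form becomes a signed sum of at most $4^{K_1}$ terms
\[
\E\,e(\theta hd)\Big(\prod_{i\in I}P_iF_0\Big)\Big(\prod_{i\in I'}P'_iG_0\Big),
\]
where $I$ and $I'$ are non-empty and disjoint. Call $\br$ and $\br'$ the primes in the positions $I$ and $I'$, and let $\bd$ now denote the remaining ones. With $\phi=\theta hd$, the term equals
\begin{equation}\label{term}
\E_\bd\E_{\br,\br'}\,e(\phi rr')X_\bd(\br')Y_\bd(\br),
\end{equation}
where
\[
X_\bd(\br')=c_0(\br')\,\E_\ba c_\tau(\ba)F(\bd,\br',\ba),\qquad
Y_\bd(\br)=\overline{c_\tau(\br)}\,\E_\bb c_0(\bb)G(\bd,\br,\bb).
\]
The tuples $\ba$ and $\bb$ now have lengths $K+|I|$ and $K+|I'|$. The norms of $X$ and $Y$ are at most $6^{K_1}=L^{O(1)}$.

\emph{Minor arcs.} Split the sum into ranges $U<r\le2U$ and $U'<r'\le2U'$. A given value of $r$ has probability at most $|I|!/(V^{|I|}U)\le L^{O(1)}/U$, and similarly for $r'$. Suppose that $|\phi-b/q|\le q^{-2}$ with $(b,q)=1$ and $q\le UU'$. By the standard bilinear estimate [I-K, Chapter 13], the form $\E_{\br,\br'}e(\phi rr')X(\br')Y(\br)$ on these ranges has norm at most
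\[
L^{O(1)}\Big(\frac1q+\frac1U+\frac1{U'}+\frac q{UU'}\Big)^{1/2}.
\]
By Dirichlet's theorem this is at most $L^{O(1)}Q^{-1/2}$, unless $\phi$ lies within $1/H$ of a fraction with denominator at most $Q$. All the exponents $O(1)$ so far are independent of $Q$.

\emph{Major arcs.} Cut each of the two ranges into $Q^2$ equal intervals, and let $r_0,r_0'$ be the left endpoints of the intervals containing $r,r'$. Fix a smooth $\varphi$ with $1_{[-1,1]}\le\varphi\le1_{[-2,2]}$. In \eqref{term} replace $e(\phi rr')$ by
\[
\sum_{q\le Q}\ \sum_{b\in\Z,\ (b,q)=1}\varphi\big(H(\phi-b/q)\big)\,e(brr'/q)\,e\big((\phi-b/q)r_0r_0'\big).
\]
The arcs are disjoint, and on them $(\phi-b/q)(rr'-r_0r_0')\ll1/Q$. So the total error is $L^{O(1)}Q^{-1/2}$, which is at most $L^{-50}$ when $Q$ is a large power of $L$.

Finally split according to $b/q$ modulo $1$, the two short intervals, and the classes of $r,r'$ modulo $q$. The negative of each piece is the model form of a kernel \eqref{comp} of order $K+|I|+|I'|$. We have $\kappa(j)\ll H^{-1}(1+|j-r_0r_0'|/H)^{-2}$, which gives \eqref{adm}.
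\end{proof}

\subsection{The sparse family}
To each kernel \eqref{comp} attach the modulus $q_0=q|\ell|$ and the Dirichlet polynomial
\[
\Gamma(\chi,t)=\sum_{\br':\ r'\in\mathcal U}c_0(\br')\chi(r')r'^{\,it-1}.
\]
Call $(\chi,t)$ \emph{large} if $\chi$ is primitive of conductor dividing $q_0$, $|\ell t|\le x^{1.001}$, and $|\Gamma(\chi,t)|>e^{-R}$.

Raise $\Gamma$ to the power $m_0=\lceil3L/\log U'\rceil\ll L^{1-\eps}$. The result is $\sum b_n\chi(n)n^{it-1}$, supported on $U'^{m_0}<n\le(2U')^{m_0}$, with
\[
|b_n|\le(6m_0k)^{m_0k}\le\cL^{m_0}.
\]
Its length exceeds $x^3$. So the discrete mean value theorem for the characters modulo $q_0$ [I-K, Chapter 9] bounds $\sum|\Gamma|^{2m_0}$ by $\cL^{m_0}$, for any set of large pairs in which the $t$ belonging to one $\chi$ are $1$-separated. Hence every large pair lies within distance $1$, for the same $\chi$, of one of at most
\[
\exp(O(m_0R))\le J_1:=\exp(L^{1-3\eps/4})
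\]
chosen pairs.

Let $\Xi$ consist of all $(\chi,t')$ with $t'\in\pi\Z$ and $|t'-t|\le3J$, where $(\chi,t)$ is a chosen pair for any of the kernels. This is a sparse family, and it does not depend on $\tau$. If $\alpha\in\cH_v$ and $\widehat\alpha=0$ on $\Xi$, then
\begin{equation}\label{small}
\widehat\alpha(\chi,t+\tau)\ll J^{-1/2}\|\alpha\|\qquad\text{for large $(\chi,t)$ and }|\tau|\le J.
\end{equation}
To see this, expand $e^{i(t+\tau)\eta}$ in a Fourier series on $v<\eta<v+2$, and keep the frequencies within $J$ of $t+\tau$. These contribute nothing to $\widehat\alpha(\chi,t+\tau)$. The error at distance $\varrho$ from the endpoints is $O(\min(1,1/(J\varrho)))$, so its norm in $\cH_v$ is $O(J^{-1/2})$.

\subsection{Bounding the comparison forms}
Let $|v-L|\le L^{3\eps}$, and let $\alpha\in\cH_v$ satisfy $\widehat\alpha=0$ on $\Xi$. Put
\[
\alpha^{(\tau)}(sm)=f(s)\alpha(m)(sm)^{i\tau}\qquad(s=s_\cW\le y,\ m_\cW=1),
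\]
and let $\alpha^{(\tau)}=0$ elsewhere. Then $\|\alpha^{(\tau)}\|\ll\|\alpha\|\log L$.

\begin{st}{Lemma A.4}
If $|\tau|\le J$, $|\beta|\le1$ and $\cK$ is one of the kernels \eqref{comp}, then $\mathcal B_\cK(\alpha^{(\tau)},\beta)$ is a negligible multiple of $\|\alpha\|$.
\end{st}
\begin{proof}
Assume that $\|\alpha\|=1$. Restrict $as$ to a dyadic range, so that $n=r'asm\asymp N$ for some $N=x^{1+o(1)}$. The form becomes
\[
\sum_{n,j}\kappa(j)F(n)G(n+jh)=\int_0^1\widehat\kappa(h\theta)\sum_nF(n)e(n\theta)\sum_{n'}G(n')e(-n'\theta)\,d\theta .
\]
Here $F(n)=n^{-1/2}\sum_{r'asm=n}1_{r'\in\mathcal U}\,c_0(\br')c_\tau(\ba)\alpha^{(\tau)}(sm)$, and $\sum|G(n')|^2\le\cL$ by \eqref{triv}. The integrand is supported within $\delta=2/(|\ell|H)$ of $q_0^{-1}\Z$.

Consider the functions
\[
\psi(n)=\Big(\frac{q_0}{\varphi(q_0/d)}\Big)^{1/2}1_{(n,q_0)=d}\,\chi(n/d)\qquad(d\mid q_0,\ \chi\bmod q_0/d),
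\]
where $\varphi$ is now Euler's function. They form an orthonormal basis for the uniform probability measure on $\Z/q_0\Z$, as do the additive characters. By Cauchy--Schwarz, the square of our form is therefore at most
\[
\cL\sum_\psi\int_{-\delta}^\delta\Big|\sum_nF(n)\psi(n)e(n\vartheta)\Big|^2d\vartheta .
\]

Put $T=1+\delta N$. For any $a_n$ supported on $n\asymp N$ we have
\begin{equation}\label{mellin}
\int_{-\delta}^\delta\Big|\sum a_ne(n\vartheta)\Big|^2d\vartheta\ll\frac{\delta N}T\int_{-\infty}^\infty\Big|\sum a_nn^{it-1/2}\Big|^2\frac{dt}{1+t^2/T^2}.
\end{equation}
Indeed, take a unit vector in $L^2[-\delta,\delta]$, and let $\Phi(\eta)$ be its Fourier transform multiplied by a smooth cutoff to $\eta\asymp N$. Then
\[
\int\big(|\Phi|^2+|\eta\Phi'|^2/T^2\big)d\eta\ll\min(1,\delta N)\ll\delta N/T .
\]
Write $\Phi(\eta)=\int\widetilde\Phi(t)\eta^{it-1/2}dt$. By Plancherel, $\int|\widetilde\Phi|^2(1+t^2/T^2)dt\ll\delta N/T$. Cauchy--Schwarz applied to $\sum a_n\Phi(n)$ now gives \eqref{mellin}.

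The integers $r'$ and $m$ are coprime to $q_0$. So, with $\chi$ replaced by the primitive character inducing it,
\[
\sum_nF(n)\psi(n)n^{it-1/2}=\Gamma(\chi,t)\mathcal D(\psi,t),\qquad
\mathcal D(\psi,t)=\widehat\alpha(\chi,t+\tau)\sum_{\ba,s}\frac{c_\tau(\ba)f(s)s^{i\tau}\psi(as)}{(as)^{1-it}} .
\]
The polynomial $\mathcal D$ is supported on integers of size $N/U'$. Apply the mean value theorem in each class modulo $q_0$, and use \eqref{triv}. For $T'\ge T$ this gives
\[
\frac{\delta N}T\sum_\psi\int_{-T'}^{T'}|\mathcal D(\psi,t)|^2dt\le\cL\,\frac{\delta N}T\Big(\frac{q_0T'U'}N+1\Big)\le\cL\,\frac{T'}T,
\]
because $\delta q_0U'=2qQ/U\le1$. Also $|\Gamma|\le\cL$. Hence the pairs with $|t|>JT$ or $|\Gamma|\le e^{-R}$ contribute at most $\cL(J^{-1}+e^{-2R})$.

The remaining pairs are large, since $|\ell|JT\le x^{1+o(1)}$. Only the $\psi$ with $d\le y$ occur, because $d\mid s$. There are at most $y$ of them for each primitive $\chi$, and they satisfy $|\psi|^2\le yL$. By \eqref{small}, these pairs contribute at most $\cL y^2J_1/J$, which is negligible.
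\end{proof}

\subsection{Proof of Theorem 2.3}
Mellin inversion gives $W(n)|n(n+h)|^{1/2}=x\int\Psi(\tau)n^{i\tau}d\tau$, with $\Psi(\tau)\ll L^{30}/(1+\tau^2)$. With $\beta$ as in \S2.2, the definition \eqref{Lambda} becomes
\[
\Lambda(\alpha)=x\,\frac{(V^2\E f^2)^K}{K!^2}\int\Psi(\tau)\,\mathcal B_{\cK_\tau}(\alpha^{(\tau)},\beta)\,d\tau .
\]
The fraction is at most $e^{6V}\le L$. By \eqref{triv}, the range $|\tau|>J$ contributes a negligible multiple of $x\|\alpha\|$. For $|\tau|\le J$, apply Theorem A.1, Lemma A.2 and Lemma A.4 to $L^{-3}\beta$. They give $\mathcal B_{\cK_\tau}(\alpha^{(\tau)},\beta)\ll L^{-45}\|\alpha\|$, and the theorem follows. \qed

\section{Proof of the transference theorem}
\subsection{Preliminary reductions}
We may assume that each kernel vanishes unless $|j|\le y^M$ and $j,a,b$ are pairwise coprime. In $\mathcal I_\cK$, the omitted terms have negligible norm by Cauchy--Schwarz, by \eqref{adm}, and because a fixed $\ba$ meets a random $\bb$ with probability at most $k^2/y_0$. In $\mathcal B_\cK$, a prime dividing both $a$ and $b$ must divide $j$. So the omitted terms are bounded by \eqref{adm} and \eqref{triv}, with $\pi(\ba)=1_{(a,j)>1}$ or its analogue for $\bb$.

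We may also assume that $\alpha(m)=0$ for $\omega(m)>R$. The omitted terms have $\omega(n'-jh)>R$, where $n'=bm'$. In any interval of length at least $x^{1/2}$, such $n'$ have density at most $2V^R/R!\le e^{-R}$. Each $n'$ has at most $L^k$ representations as $bm'$, and $|\beta|\le1$. So by \eqref{triv} these terms contribute at most $\cL e^{-R/2}\|\alpha\|$.

Call a set $S\subset\cP$ of $M$ primes \emph{good} if the following holds for every $q\in\cP\setminus S$ and every class modulo $q$. The subsets of $S$ with at most $R$ elements and with product in that class cover, together, at most $M^{1/2}$ elements of $S$.

\begin{st}{Lemma B.1}
With probability at least $1-y_0^{-1/2}$, the entries of a random element of $\cP^M$ are distinct and form a good set.
\end{st}
\begin{proof}
A repetition has probability at most $M^2/y_0$. Put $d=\lceil4L^\eps\rceil$, so that $(d+1)R\le M^{1/2}$. If goodness fails at $q$, we can choose index sets $I_0,\dots,I_d$ of size at most $R$, with congruent products, such that each $I_t$ with $t\ge1$ contains an index lying in no earlier set. Given the other primes indexed by $I_0\cup\dots\cup I_t$, the prime with that index must lie in one class modulo $q$. This has probability at most $L/y_0$. So goodness fails with probability at most $y(M+1)^{R(d+1)}(L/y_0)^d\le1/y$.
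\end{proof}

A \emph{state} is a pair $\sv=(n,S)$ with $n\in\Z$ and $S$ good. Write $\Pi_S$ for the product of the primes in $S$. Define the matrix
\[
\sA\big((n,S),(n',S')\big)=\sum_\cK\frac{(M-k)!}{M!\,V^k}\sum_{j,\ba,\bb}\cK(j,\ba,\bb).
\]
In the inner sum, $\ba$ and $\bb$ run over the orderings of $S\setminus S'$ and $S'\setminus S$, which must have $k$ elements, and $n'-n=jh\Pi_{S\cap S'}$. The absolute row and column sums are at most $y^{O(M)}$.

Let $\xi\in\prod_{p\in\cP}\Z/p\Z$. Say that $p$ \emph{hits} $n$ if $n\equiv\xi_p\pmod p$. A state $(n,S)$ is \emph{active} if every prime of $S$ hits $n$ and at most $R$ other primes do. Let $\sA_\xi$ be $\sA$ with the rows and columns of the inactive states set to zero. The integers correspond to $\xi=0$, but we first take $\xi$ uniformly at random.

\subsection{Resampling one residue}
Consider finitely supported families $F=(F_\sv(\xi))$ with two properties. The function $F_{(n,S)}$ does not depend on the $\xi_p$ with $p\in S$, and it vanishes if more than $R$ primes outside $S$ hit $n$. Let $\xi^{(q)}$ be $\xi$ with the coordinate $q$ resampled independently. Put
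\[
\|F\|^2=\sum_\sv\frac{\E_\xi|F_\sv|^2}{\Pi_S},\qquad
\mathcal E(F)=\sum_\sv\frac1{\Pi_S}\sum_{q\notin S}\E\,|F_\sv(\xi)-F_\sv(\xi^{(q)})|^2,
\]
and $\|F\|_*^2=\|F\|^2+\mathcal E(F)/L$. Thus $\|F\|^2$ is the expected sum of $|F_\sv|^2$ over the active states.

\begin{st}{Lemma B.2}
For any two such families,
\[
\E_\xi\sum_{\sv,\sv'}\sA_\xi(\sv,\sv')F_\sv G_{\sv'}\ll L^{-50}\|F\|_*\|G\|_* .
\]
\end{st}
\begin{proof}
Extend $F$ and $G$ by zero to all lists in $\cP^M$. Let $\xi^{\bb\to n'}$ be $\xi$ with the coordinates in $\bb$ reset so as to hit $n'$. The left side equals
\[
\frac{V^M}{M!}\sum_\cK\sum_{n,j}\E_{\bd,\ba,\bb}\,\cK(j,\ba,\bb)\,\E_\xi\,F_\sv(\xi^{\bb\to n'})\,G_{\sv'}(\xi^{\ba\to n}),
\]
where $n'=n+jhd$, $\sv=(n;\bd,\ba)$ and $\sv'=(n';\bd,\bb)$. Suppose that both arguments are replaced by $\xi$. For each fixed $\xi$ we then have $V^M/M!$ times the sum of the model forms. So the result is $O(L^{-50}\|F\|\|G\|)$, and it remains to bound the effect of the replacement.

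Let $\mathcal C$ be the event that each of $n,n'$ is hit by at most $R$ primes outside $\bd,\ba,\bb$. The product vanishes off $\mathcal C$, both before and after the replacement. We claim that, for each $j$,
\begin{equation}\label{infl}
\frac{V^M}{M!}\sum_n\E'_{\bd,\ba,\bb}\E_\xi\,1_{\mathcal C}\,|F_\sv(\xi^{\bb\to n'})-F_\sv(\xi)|^2\le k^2\Big(\frac{R+k}{M^{1/2}}\Big)^k\mathcal E(F).
\end{equation}
The dash restricts the sum to distinct primes and to $(b,j)=1$. The factor in front of $\mathcal E(F)$ is negligible, since $k\ge K\gg\log L$. The same bound holds for $G$, so the lemma follows from \eqref{infl}, Cauchy--Schwarz and \eqref{adm}.

To prove \eqref{infl}, let $\xi^i$ be $\xi$ with only $b_1,\dots,b_i$ reset. The square is at most $k\sum_i|F_\sv(\xi^i)-F_\sv(\xi^{i-1})|^2$. The pair $(\xi^i,\xi^{i-1})$ has the law of $(\xi,\xi^{(b_i)})$ conditioned on $b_1,\dots,b_i$ hitting $n'$. This condition has probability $1/(b_1\cdots b_i)$, which is at least the probability of drawing $b_1,\dots,b_i$.

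On $\mathcal C$, at most $R+k$ primes outside $S=\bd\cup\ba$ hit $n'$ under $\xi^i$. So, after the conditioning is undone, there are at most $(R+k)^k$ choices for $b_1,\dots,b_{i-1}$. With $q=b_i$, the mean over $\bb$ and $\xi$ of the $i$-th term is at most
\[
(R+k)^k\sum_{q\notin S,\ q\nmid j}\E\,1_{\xi_q\equiv n'}\,|F_\sv(\xi)-F_\sv(\xi^{(q)})|^2 .
\]
Now fix $n$, $S$, $q$, $\xi$ and $\xi^{(q)}$. The entries of $\ba$ form a uniformly random $k$-subset of $S$, and only $n'=n+jh\Pi_S/a$ depends on this subset. Since $q\nmid jh\Pi_S$, the condition $\xi_q\equiv n'$ allows at most one class for $a$ modulo $q$. As $S$ is good, this has probability at most $M^{-k/2}$. This proves \eqref{infl}.
\end{proof}

\subsection{Approximation by functions of low degree}
Put $s=\lfloor L^{1/5}\rfloor$ and $N=\lfloor L^{1/2}\rfloor$. A function of $\xi$ has \emph{degree at most $N$} if it is a sum of functions each depending on at most $N$ coordinates. For such a function $\Phi$, the orthogonal (Efron--Stein) decomposition gives
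\begin{equation}\label{ES}
\sum_q\E\,|\Phi(\xi)-\Phi(\xi^{(q)})|^2\le2N\,\E|\Phi|^2 .
\end{equation}
For an arbitrary function the same holds with $y$ in place of $N$.

\begin{st}{Lemma B.3}
Let $|\Phi|\le1$, and suppose that $\Phi(\xi)$ depends only on which primes hit which points of a set of at most $2s+1$ integers. Then $\Phi$ lies within $e^{-N}$, in $L^2$, of a function of degree at most $N$. This remains true if some coordinates are frozen. Moreover, the mean of $\Phi((-n\bmod p)_p)$ over an interval of length at least $x^{1/2}$ is $\E\Phi+O(e^{-N})$.
\end{st}
\begin{proof}
Let $Z$ be the number of primes that hit the set. For $\mathcal T\subset\cP$, let $\Phi_{\mathcal T}$ be the value of $\Phi$ after erasing all hits by primes outside $\mathcal T$. Then
\[
\Phi=\sum_{\mathcal T}\ \sum_{\mathcal T'\subset\mathcal T}(-1)^{|\mathcal T\setminus\mathcal T'|}\Phi_{\mathcal T'} .
\]
The inner sum depends only on the coordinates in $\mathcal T$. It is bounded by $2^{|\mathcal T|}$, and it vanishes unless every prime of $\mathcal T$ hits the set.

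Keep the terms with $|\mathcal T|<N$. There is no error if $Z<N$. Otherwise $\binom Zi\le\binom Ni\binom ZN$ for $i\le N$, so the error is at most
\[
1+\sum_{i<N}2^i\binom Zi\le3^N\binom ZN\le3^{-N}10^Z .
\]
Since $\E\,100^Z\le e^{O(sV)}$, the first claim follows. With frozen coordinates, use only the other primes.

The truncated sum and $3^N\binom ZN$ are sums of at most $y^N$ functions, each bounded by $3^N$ and of period at most $y^N=x^{o(1)}$ in $n$. So their means over the interval equal their expectations up to $x^{-1/2+o(1)}$. This gives the last claim.
\end{proof}

\subsection{A high power of the matrix}
Fix a state $\sv_0$. Let $F^{(0)}$ be the indicator of $\sv_0$ when $\sv_0$ is active, and zero otherwise. Obtain $F^{(1)},\dots,F^{(s)}$ by applying $\sA_\xi$ and $\sA_\xi^*$ alternately. We regard these as families of the above kind, by evaluating $F^{(t)}_{(n,S)}$ with the coordinates in $S$ set to hit $n$.

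Each $F^{(t)}_\sv$ is a sum, over the paths from $\sv_0$ to $\sv$, of a constant times the indicator that all states of the path are active. The absolute values of all these constants sum to at most $y^{O(Ms)}\le e^{N/4}$. So Lemma B.3 and \eqref{ES} give
\[
\mathcal E(F^{(t)})\ll N\|F^{(t)}\|^2+ye^{-3N/2}.
\]
Hence $\|F^{(t)}\|_*\ll\varrho_t:=\max(\|F^{(t)}\|,e^{-N/2})$.

Apply Lemma B.2 to $F^{(t)}$ and $F^{(t+1)}$, with one of them conjugated. It gives $\|F^{(t+1)}\|^2\le CL^{-50}\varrho_t\varrho_{t+1}$ for a constant $C\ge1$. Thus $\varrho_{t+1}\le\max(CL^{-50}\varrho_t,e^{-N/2})$. Since $\varrho_0\le1$, we obtain
\[
\E_\xi\,(\sA_\xi^*\sA_\xi)^s(\sv_0,\sv_0)=\|F^{(s)}\|^2\le(CL^{-50})^{2s}.
\]

Let $\mathsf P=(\sA_0^*\sA_0)^s$. By translation, its diagonal entry at $(n,S)$ is the diagonal entry of $(\sA_\xi^*\sA_\xi)^s$ at $(0,S)$ for $\xi=(-n\bmod p)_p$. Expand this entry into paths and apply the last part of Lemma B.3. For every good $S$ and every set $I$ of at least $x^{1/2}$ consecutive integers, we get
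\begin{equation}\label{diag}
\frac1{|I|}\sum_{n\in I}\mathsf P\big((n,S),(n,S)\big)\le2(CL^{-50})^{2s}.
\end{equation}

\subsection{Returning to the arithmetic form}
On the states with $\Pi_S\mid n\ne0$, put
\[
F_{(n,S)}=\frac{\alpha(n/\Pi_S)}{|n|^{1/2}},\qquad G_{(n,S)}=\frac{\beta(n/\Pi_S)}{|n|^{1/2}},
\]
and let both vanish elsewhere. They are supported on states that are active for $\xi=0$. With $\Theta=V^M/M!$, their $\ell^2$ norms satisfy $\|F\|_2^2\le\Theta\|\alpha\|^2$ and $\|G\|_2^2\le4\Theta L$.

The matrix $\mathsf P$ is positive semidefinite. Each of its rows has at most $y^{4M}$ non-zero entries, because $n'-n$ must be $h$ times an integer of size at most $2sy^{2M}$. This count does not depend on the size of $h$. Now $|G_{(n,S)}|^2\le1/|n|$, and $G$ is supported on $x^{1/2}<|n|\le x^3$. So \eqref{diag} gives
\[
\langle\mathsf PG,G\rangle\le y^{4M}\sum_\sv|G_\sv|^2\,\mathsf P(\sv,\sv)\le y^{6M}(CL^{-50})^{2s}.
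\]
Both $y^{M/s}$ and $\Theta^{-1/s}$ are bounded. H\"older's inequality for the spectral measure of $G$ therefore gives
\[
\|\sA_0G\|_2^2\le\|G\|_2^{2-2/s}\langle\mathsf PG,G\rangle^{1/s}\ll\Theta L^{-99}.
\]
Consequently
\[
\Theta^{-1}\sum_{\sv,\sv'}\sA_0(\sv,\sv')F_\sv G_{\sv'}\ll L^{-49}\|\alpha\| .
\]

Substitute $n=dam$ and $n'=dbm'$. The left side becomes $\sum_\cK\mathcal B_\cK(\alpha,\beta)$, except that each term is multiplied by the probability over $\bd$ that both $(\bd,\ba)$ and $(\bd,\bb)$ list good sets. This probability differs from $1$ by at most $\pi(\ba)+\pi(\bb)$, where $\pi(\ba)$ is the probability that $(\bd,\ba)$ does not list a good set. By Lemma B.1, $\E\pi^2\le y_0^{-1/2}$. So by \eqref{triv} the difference is a negligible multiple of $\|\alpha\|$. This proves Theorem A.1. \qed

\end{document}
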